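\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Fb}{\overline{F}}
\newcommand{\Gb}{\overline{G}}
\newcommand{\hh}{\widehat{h}}
\newcommand{\hull}[2]{\langle #1\rangle_{#2}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Ver}{\operatorname{Ver}}
\newcommand{\hgt}{\operatorname{ht}}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
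\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Problem}[Theorem]{Problem}
\numberwithin{equation}{section}

\title[The optimal geometric Bogomolov bound]{Universal vector extensions modulo $p$ and the optimal geometric Bogomolov bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a proper subvariety that generates an abelian variety $A$ of dimension $g$ over a function field of characteristic zero. We prove that the essential minimum of $X$ is at least $c(g)h_{\min}(A)/\omega(X)$, where $\omega(X)$ is the obstruction index of $X$ and $h_{\min}(A)$ is the least Faltings height of a simple factor of $A$. This bound is optimal, and it settles the function field analogue of a conjecture of David and Philippon in characteristic zero. We also obtain a bound for arbitrary subvarieties, which implies the geometric Bogomolov conjecture in characteristic zero, and an optimal count of small points. In positive characteristic, we show that the analogue is false. The proofs use reduction modulo a large prime and the universal vector extension.
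\end{abstract}

\maketitle

\section{Introduction}

This paper determines how fast the essential minimum of a subvariety of an abelian variety over a function field of characteristic zero can decrease as the degree of the subvariety grows.

\subsection{Background}

The geometric Bogomolov conjecture concerns an abelian variety $A$ over the algebraic closure of a function field. It asserts that a subvariety with dense small points is special, that is, the sum of a torsion subvariety and the image of a constant subvariety of the trace. Gubler \cite{Gu} proved it when $A$ is totally degenerate at some place. Yamaki \cite[Theorem~1.5]{Ya} reduced the general case to that of nowhere degenerate abelian varieties with trivial trace. The conjecture was then proved in characteristic zero by Gao and Habegger \cite{GH} and by Cantat, Gao, Habegger and Xie \cite{CGHX}, and in every characteristic by Xie and Yuan \cite{XY}.

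These theorems say that the essential minimum of a non-special subvariety is positive. The next question is how large it is. Over number fields, David and Philippon \cite{DP} conjectured a lower bound that is inversely proportional to the least degree of a hypersurface containing the subvariety. Bounds of this shape, up to logarithmic factors, were proved for tori by Amoroso and David \cite{AD} and by Amoroso and Viada \cite{AV}, and for abelian varieties with enough ordinary primes by Galateau \cite{Ga}. Those arguments rely on torsion points being $p$-adically close to the origin. A function field of characteristic zero has no such places, and when $A$ is nowhere degenerate it has no place of bad reduction to use instead.

\subsection{Notation and convention}

Let $k$ be an algebraically closed field, let $\mathfrak{B}$ be a normal projective variety of positive dimension over $k$ with an ample line bundle $\mathcal{H}$, and put $K=k(\mathfrak{B})$. Heights over $\Kb$ are taken with respect to $\mathcal{H}$, as in \cite[\S~1.2]{Ya}. \emph{We assume that $k$ has characteristic zero unless we say otherwise.}

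Let $A$ be an abelian variety of dimension $g$ over $\Kb$. Its stable Faltings height $h(A)$ is the $\mathcal{H}$-degree of the Hodge bundle of a semistable model over a finite extension $K'$, divided by $[K':K]$. It is nonnegative, additive in products and invariant under isogenies, and it vanishes exactly when $A$ is constant (cf.\ \cite{MB, FC}). For $A\neq 0$, put
\[
h_{\min}(A):=\min\{h(A')\mid A' \text{ is a simple factor of } A\}.
\]
Thus $h_{\min}(A)>0$ if and only if $A$ has trivial $\Kb/k$-trace.

Subvarieties are closed and irreducible. A \emph{coset} is a translate of an abelian subvariety. A subvariety $X\subset A$ is \emph{transverse} if it lies in no coset other than $A$. For any subvariety $X$, we denote by $A_X$ the quotient of the abelian subvariety generated by $X-X$ by the stabilizer $\Stab(X)$.

Let $L$ be an even ample line bundle on $A$ with canonical height $\hh_L$. The \emph{essential minimum} $\mu_L(X)$ is the infimum of the $\epsilon$ such that the points of $X(\Kb)$ with $\hh_L\le\epsilon$ are dense in $X$. For $X\neq A$, the \emph{obstruction index} is
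\[
\omega_L(X):=\min\{\deg_LZ/\deg_LA\mid Z \text{ is an effective divisor containing } X\}.
\]
We say that $X$ is \emph{cut out in degree $\delta$} if it is an irreducible component of an intersection of effective divisors $Z$ with $\delta L-Z$ nef. Numerical equivalence is written $\equiv$. The quadratic form $\hh_L$ is linear in the numerical class of $L$, so it is also defined for $\QQ$-classes.

\subsection{The quantitative problem and known results}

The function field analogue of the conjecture of David and Philippon is the following.

\begin{Problem}\label{prob}
Let $K$ have any characteristic, and let $A$ have trivial trace. Is there a $c>0$, depending only on $A$ and $L$, such that $\mu_L(X)\ge c/\omega_L(X)$ for all transverse $X\subsetneq A$?
\end{Problem}

For a curve in its jacobian, there are explicit or uniform bounds due to Cinkir \cite{Ci}, to Looper, Silverman and Wilms \cite{LSW}, and to Yuan \cite{Yu}. For general subvarieties, Lin, Lu and Yap \cite{LLY} have extended the gap principle of Gao, Ge and K\"uhne \cite{GGK} to function fields of curves in any characteristic. In characteristic zero, and in terms of the essential minimum, their result reads as follows.

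\begin{Theorem}[Theorem~1.2 in \cite{LLY}]\label{thm:LLY}
If $X\subset A$ is transverse, has finite stabilizer and satisfies $\deg_LX\le D$, then $\mu_L(X)\ge\epsilon(g,D)\,h(A)$, where $\epsilon(g,D)>0$.
\end{Theorem}

The constant $\epsilon(g,D)$ comes from a compactness argument, which does not say how it depends on $D$.

\subsection{Results and ideas}

Below, $c(g)$ and $C(g)$ are positive constants that depend only on $g=\dim A$. They are independent of $K$, $A$ and $L$. Our main result answers Problem~\ref{prob} in characteristic zero, with the exact dependence on $A$.

\begin{Theorem}\label{thm:main}
Every transverse subvariety $X\subsetneq A$ satisfies
\[
\mu_L(X)\ \ge\ c(g)\,h_{\min}(A)\,\max\left\{\frac{1}{\omega_L(X)},\ \left(\frac{\deg_LA}{\deg_LX}\right)^{1/\codim X}\right\}.
\]
\end{Theorem}

The second result needs no assumption on $X$, and it remains meaningful when the trace is nontrivial.

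\begin{Theorem}\label{thm:delta}
Every subvariety $X\subset A$ that is cut out in degree $\delta>0$ satisfies
\[
\mu_L(X)\ge c(g)\,h(A_X)/\delta .
\]
\end{Theorem}

One can always take $\delta=3^g\deg_LX$, so this contains Theorem~\ref{thm:LLY}. It also gives a new proof of the geometric Bogomolov conjecture in characteristic zero (Remark~\ref{rem:GBC}). The third result describes all the small points of a closed subset.

\begin{Theorem}\label{thm:count}
Assume that $A$ has trivial trace. Let $Z\subset A$ be the common zero set of some sections of $L^{\otimes\delta}$, and let $z\in A(\Kb)$. Then the Zariski closure of
\[
\bigl\{x\in Z(\Kb)\bigm| \hh_L(x-z)\le c(g)\,h_{\min}(A)/\delta\bigr\}
\]
is a finite union of cosets $T_i$ with $\sum_i\delta^{\dim T_i}\deg_LT_i\le C(g)\,\delta^g\deg_LA$.
\end{Theorem}

These theorems are optimal up to the values of the constants (Remark~\ref{rem:sharp}). The assumption on the characteristic is also necessary. Proposition~\ref{prop:charp} shows that the answer to Problem~\ref{prob} is negative in every positive characteristic. We do not determine the correct exponent there.

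We now explain the idea. If $X$ is transverse, the Hodge bundle of $A$ provides a differential form of top degree on $X$ that vanishes along about $h(A)/g$ fibers of a model. On the other hand, suppose that a variety in $\PP^N$ is defined by equations of degree $m$ and has many points of height at most $\beta$. Then adjunction shows that a form on it vanishes along at most $O(m\beta)$ fibers (Proposition~\ref{prop:forms}). Applied to $X$ itself this gives nothing, because the Weil height and the canonical height differ by a multiple of $h(A)$.

We therefore reduce modulo a very large prime $p$ and twist by Frobenius, which multiplies the first number by $p$. The twist $A^{(p)}$ is the subgroup $pG$ of the universal vector extension $G$ of $A$, and on this subgroup the difference of heights is bounded independently of $p$ (Lemma~\ref{lem:heights}). The subgroup $A^{(p)}\subset G$ is defined by equations of degree $p$. The main point is that, when $X$ has finite stabilizer, the twist of a suitable $[\ell]^{-1}X$ is defined in $G$ by equations of degree $\eta p$, with $\eta$ as small as we like (Proposition~\ref{prop:isolated}). This factor $\eta$ absorbs the difference of heights.

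Multiplication by $p$ in a vector extension is a classical device; compare the work of Raynaud \cite{Ra} and Buium \cite{Bu} on torsion points. Our use of the Hilbert function estimates of \cite{Ch, CP} along a chain of subvarieties, and the passage from one hypersurface to a count of small points, follow Amoroso and Viada \cite{AV}.

\subsection{Organization}

In \S~\ref{sec:prelim}, we reduce to a one-dimensional base and introduce hulls of sets of points. In \S~\ref{sec:forms}, we prove the inequality between forms and small points. In \S~\ref{sec:vector}, we study the universal vector extension. The theorems are proved in \S~\ref{sec:application}, where we also discuss their sharpness. The appendix contains the estimates for Hilbert functions.

\section{Preliminaries}\label{sec:prelim}

\subsection{Reduction to the function field of a curve}

Suppose that $\dim\mathfrak{B}\ge2$. Replacing $\mathcal{H}$ by a multiple rescales all heights by one factor, so we may assume that $\mathcal{H}$ is very ample. Let $B$ be the intersection of $\dim\mathfrak{B}-1$ generic hyperplanes, defined over an algebraically closed extension $k_1$ of $k$, and put $K_1=k_1(B)\supset K$.

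Let $\mathfrak{B}'$ be the normalization of $\mathfrak{B}$ in a finite extension. By Bertini's theorem, the preimage of $B$ in $\mathfrak{B}'_{k_1}$ is a smooth connected curve. It avoids every closed subset of codimension $2$ defined over $k$, and the degree of a divisor on it is the $\mathcal{H}$-degree. Hence canonical heights and Faltings heights are unchanged by the extension $\Kb\subset\overline{K_1}$. Dense sets remain dense, and abelian subvarieties over $\overline{K_1}$ are defined over $\Kb$ by Chow's theorem. Thus Theorems~\ref{thm:main}--\ref{thm:count} over $K_1$ imply the same theorems over $K$.

From now on, $K=k(B)$ for a smooth projective curve $B$.

\subsection{Hulls}

Let $A$ be an abelian variety over an algebraically closed field of any characteristic, let $L$ be an ample line bundle, and let $S$ be a set of closed points. The \emph{hull} $\hull{S}{L}$ is the common zero set of all sections of all $L\otimes\mathcal{P}$, with $\mathcal{P}\in\Pic^0(A)$, that vanish on $S$. It depends only on the closure of $S$ and on the numerical class of $L$, and it commutes with translations. If $S\subset S'\subset\hull{S}{L}$, then $\hull{S'}{L}=\hull{S}{L}$.

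\begin{Lemma}\label{lem:hull}
\begin{enumerate}
\item If $Z\supset S$ is an effective divisor and $L-Z$ is ample, then $\hull{S}{L}\subset Z$. In particular, $\hull{S}{tL}$ decreases as $t$ increases.
\item If $\psi:A'\to A$ is an isogeny of degree prime to the characteristic, then $\hull{\psi^{-1}S}{\psi^*L}=\psi^{-1}\hull{S}{L}$.
\item If $L'$ is ample on an abelian variety $A'$, then $\hull{A'\times S}{L'\boxtimes L}=A'\times\hull{S}{L}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
An ample class contains an effective divisor, and the translates of this divisor have no common point. This gives (1), and with the K\"unneth formula it gives (3).

For (2), every line bundle numerically equivalent to $\psi^*L$ has the form $\psi^*(L\otimes\mathcal{P})$. The space of its sections vanishing on $\psi^{-1}S$ is stable under $\ker\psi$, so it is spanned by eigenvectors. The eigenvectors are exactly the pull-backs of sections vanishing on $S$ of the bundles $L\otimes\mathcal{P}\otimes\mathcal{P}'$ with $\psi^*\mathcal{P}'$ trivial.
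\end{proof}

In characteristic zero, we extend the definition to an ample $\QQ$-class $L$ by the rule $[n]^{-1}\hull{S}{L}=\hull{[n]^{-1}S}{n^2L}$, where $n^2L$ is integral. By (2), this does not depend on $n$, and all the properties above remain true.

\begin{Lemma}\label{lem:omega}
Let $X\subsetneq A$ be a subvariety over $\Kb$, and let $L$ be an ample line bundle. Then $\hull{X}{tL}\neq A$ for every rational number
\[
t>g\min\bigl\{\omega_L(X),\ (\deg_LX/\deg_LA)^{1/\codim X}\bigr\}.
\]
\end{Lemma}

\begin{proof}
Let $Z$ be an effective divisor. The roots of the polynomial $t\mapsto(tL-Z)^g$ are real and nonnegative, and their sum is $g\deg_LZ/\deg_LA$. So $tL-Z$ is ample for larger $t$. By Lemma~\ref{lem:hull}~(1), this settles the case $t>g\,\omega_L(X)$.

For the other case, put $d=\dim X$, embed $A$ by $3L$, and let $n\to\infty$ with $\nu=tn^2/3$ integral. We have $\deg_L[n]^{-1}X=n^{2(g-d)}\deg_LX$. By Lemma~\ref{lem:hilbert}~(1), the Hilbert function of $[n]^{-1}X$ at $\nu$ is at most $(1+o(1))n^{2g}t^d\deg_LX/d!$. That of $A$ equals $n^{2g}t^g\deg_LA/g!$, which is larger because $g!/d!\le g^{g-d}$.
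\end{proof}

\section{Differential forms and small points in projective space}\label{sec:forms}

In this section, $\kappa$ is an algebraically closed field of any characteristic, $B$ is a smooth projective curve of genus $\gamma$ over $\kappa$, and $F=\kappa(B)$. The Weil height $\hgt$ on $\PP^N(\Fb)$ is normalized so that the height of an $F$-point is the degree of the corresponding map $B\to\PP^N$.

Let $Y\subset\PP^N$ be a closed subscheme of pure dimension, with Hilbert function $H_Y$. We call $Y$ \emph{isolated in degree $m$} if each irreducible component of $Y$ is an irreducible component of the common zero set of the homogeneous polynomials of degree $m$ in its ideal.

Suppose that $Y\subset\PP^N_F$ is geometrically reduced. Let $\mathcal{Y}$ be its closure in $\PP^N\times B$, and let $f:\mathcal{Y}'\to B$ be the normalization of $\mathcal{Y}$. We say that $Y$ \emph{carries a form of weight $w$} if, for some line bundle $D$ on $B$ of degree at least $w$, the sheaf $\omega_{\mathcal{Y}'}\otimes f^*(\omega_B\otimes D)^{-1}$ has a section that is nonzero on every component. Here $\omega_{\mathcal{Y}'}$ is the dualizing sheaf. Its sections are the rational forms of top degree that are regular in codimension $1$.

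\begin{Proposition}\label{prop:forms}
Let $Y\subsetneq\PP^N_F$ be geometrically reduced of pure dimension $d\ge1$. Assume that $Y$ is isolated in degree $m$ and carries a form of weight $w$. Let $S\subset Y(\Fb)$ be a set of points of height at most $\beta$ such that every homogeneous polynomial of degree $8N^3m$ over $\Fb$ that vanishes on $S$ vanishes on $Y$. Then
\[
w\le 24N^3m\beta+N(2\gamma+1).
\]
\end{Proposition}

\begin{proof}
Put $c=N-d$, $n=8N^2m$ and $H=H_Y(n)$. The assumption on $S$ also holds in all lower degrees, as one sees by multiplying by powers of the coordinates.

\emph{Step 1: equations of small height.}
Let $I\subset F[x_0,\dots,x_N]_n$ be the space of polynomials vanishing on $Y$. It is the generic fiber of a subbundle $\mathcal{I}$ of the trivial bundle $\OO_B\otimes\kappa[x_0,\dots,x_N]_n$. The quotient $\mathcal{R}$ has rank $H$. By assumption, there are $y_1,\dots,y_H\in S$ such that, over a finite cover of $B$, the evaluation map $\mathcal{R}\to\bigoplus_iy_i^*\OO(n)$ is generically bijective. Hence $-\deg\mathcal{I}=\deg\mathcal{R}\le Hn\beta$.

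Take a divisor $E$ on $B$ of degree $\lceil2n\beta\rceil+2\gamma$. Then $r:=h^0(\OO_B(E))=\deg E+1-\gamma>2n\beta$. Let $J\subset I$ be the $F$-span of $H^0(\mathcal{I}(E))$. A suitable set of $\dim J$ coefficients determines an element of $J$, so $h^0(\mathcal{I}(E))\le r\dim J$. The Riemann--Roch theorem gives $h^0(\mathcal{I}(E))\ge r\dim I-Hn\beta$. Therefore
\begin{equation}\label{eq:codim}
\dim I/J<H/2 .
\end{equation}

We claim that $J$ generates the maximal ideal $\mathfrak{m}_\zeta\subset\OO_{\PP^N_F,\zeta}$ at some generic point $\zeta$ of $Y$. Suppose not. For each $\zeta$, choose an ideal of colength $2$ containing $J$ and $\mathfrak{m}_\zeta^2$. These ideals define a subscheme $Y_2$ of degree $2\deg Y$ whose ideal contains $J$ and the squares of all equations of $Y$. So $Y_2$ is isolated in degree $2m$, and Lemma~\ref{lem:hilbert} gives
\[
H_{Y_2}(n)\ge2\deg Y\binom{n-2Nm+d}{d}\ge2\Bigl(1-\frac{2Nmd}{n}\Bigr)H\ge\frac32H .
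\]
But $H_{Y_2}(n)\le H+\dim I/J$, which contradicts \eqref{eq:codim}. Thus there are a generic point $\zeta$ and sections $f_1,\dots,f_c\in H^0(\mathcal{I}(E))$ that generate $\mathfrak{m}_\zeta$.

\emph{Step 2: adjunction.}
On $W=\PP^N\times B$, the $f_i$ are sections of $\OO(n)\boxtimes\OO(E)$ that vanish on $\mathcal{Y}$. Their Koszul complex therefore maps to $\OO_{\mathcal{Y}}$. Dualizing, taking cohomology in degree $c$ and restricting to $\mathcal{Y}$, we obtain a homomorphism
\[
\omega_{\mathcal{Y}}=\mathcal{E}xt^c_W(\OO_{\mathcal{Y}},\omega_W)\longrightarrow\omega_W\otimes\bigl(\OO(cn)\boxtimes\OO(cE)\bigr)\big|_{\mathcal{Y}} .
\]
It is an isomorphism at $\zeta$, where the Koszul complex is a resolution. The trace map of the finite birational morphism $\mathcal{Y}'\to\mathcal{Y}$ sends $\omega_{\mathcal{Y}'}$ to $\omega_{\mathcal{Y}}$. So the given form yields a section
\[
\phi\in H^0\bigl(\mathcal{Y},\ \OO(n')\boxtimes(\OO(cE)\otimes D^{-1})\bigr),\qquad n'=cn-N-1,
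\]
which is nonzero at $\zeta$.

The restriction of $\phi$ to $Y$ comes from a polynomial of degree $n'$. Indeed, put $T=F[x_0,\dots,x_N]$. The same construction over $T$ gives a graded homomorphism
\[
\Omega:=\Ext^c_T(T/I_Y,T(-N-1))\longrightarrow(T/I_Y)(n').
\]
The canonical module $\Omega$ has depth at least $2$, because $\dim T/I_Y\ge2$. Hence $H^0(Y,\omega_Y)=\Omega_0$, and the assertion follows.

Since $n'\le8N^3m$, there is a $y\in S$ with $\phi(y)\neq0$. Taking degrees on the curve defined by $y$ gives $0\le n'\hgt(y)+c\deg E-\deg D$. Thus $w\le Nn\beta+N(2n\beta+2\gamma+1)$.
\end{proof}

\section{The universal vector extension}\label{sec:vector}

In this section, we construct the projective varieties to which Proposition~\ref{prop:forms} will be applied.

\subsection{Embeddings and heights}

Consider the universal abelian scheme $\mathcal{A}$ over the moduli scheme, over $\ZZ[1/6]$, of principally polarized abelian varieties of dimension $g$ with level $3$ structure. Let $M$ be the square of the pull-back of the Poincar\'e bundle by the graph of the polarization. It is even, rigidified and relatively very ample, and its numerical class is four times the principal polarization. Let
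\[
0\to\VV\to G\xrightarrow{\ \pi\ }\mathcal{A}\to0
\]
be the universal vector extension \cite{MM}. Here $\VV$ is a vector group of rank $g$, and the construction commutes with base change. Over a field, every extension of the abelian variety $A$ by a vector group is a push-out of $G$, and push-out identifies the linear forms on $\VV$ with $\Ext^1(A,\GG_a)$.

The affine bundle $G$ is the complement of the hyperplane at infinity $\xi$ in a $\PP^g$-bundle $\pi:\Gb\to\mathcal{A}$. Translations extend to $\Gb$. For $\ell$ invertible, $[\ell]$ extends to a finite \'etale endomorphism of $\Gb$ of degree $\ell^{2g}$, with $[\ell]^*\xi=\xi$.

Fix a finite cover of the moduli scheme by affine open sets $\Spec R$, over each of which the following hold.
\begin{itemize}
\item The vector group $\VV$ is trivial.
\item Sections $\theta_i$ of $M$ embed $\mathcal{A}$ in a projective space.
\item For some $a\ge1$, sections of $\OO(\xi)\otimes\pi^*M^{\otimes a}$ embed $\Gb$ in $\PP^N_R$.
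\end{itemize}
The action $G\times_R\Gb\to\Gb$ is described by finitely many polynomial formulas. Hence there is an integer $b\ge1$ with the following property. On each geometric fiber, $\Gb$ is the zero set of homogeneous polynomials of degree $b$, and every translation of $\Gb$ is given locally by homogeneous polynomials of degree $b$. Since the cover is finite, we regard $a$, $b$ and $N$ as constants that depend only on $g$.

A homomorphism $s$ from one of the rings $R$ to a field gives an abelian variety $A$ with all this structure. We call it a \emph{marked} abelian variety. Fix generators $r_1,\dots,r_n$ of the ring $R$. If the field is $F=\kappa(B)$, put
\[
\rho:=\hgt(1:s(r_1):\dots:s(r_n)).
\]

\begin{Lemma}\label{lem:heights}
There is a $C_0\ge1$, depending only on $g$, such that the following hold for every marked abelian variety $A$ over $F=\kappa(B)$.
\begin{enumerate}
\item $|\hh_M(x)-\hgt(\theta(x))|\le C_0\rho$ for all $x\in A(\Fb)$.
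\item If $\kappa$ has characteristic $p>0$, then $\hgt(y)\le a\,\hh_M(\pi(y))+C_0\rho$ for all $y\in pG(\Fb)$.
\item If $\kappa$ has characteristic $0$, then $\rho\le C_0h(A)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The letter $C$ stands for constants that depend only on $g$. Let $v$ be a place of $\Fb$, and put $\rho_v=\log\max_j\{1,|s(r_j)|_v\}$. Let $U_i\subset\mathcal{A}$ be the affine open set where $\theta_i\neq0$. Say that $x$ is \emph{centered in $U_i$} if $|\theta_i(x)|_v=\max_j|\theta_j(x)|_v$.

A regular function on a closed subscheme of a product of the $U_i$ is a polynomial with integer coefficients in the $r_j$ and the affine coordinates. So at centered points, the logarithm of its absolute value is at most $C\rho_v$. We use this for finitely many functions only.

Apply it to $\theta_j(2x)/\theta_i(x)^4$ and to its inverse, on the graph of $[2]$ in $U_i\times U_j$. Summing over $v$ gives $|\hgt\theta(2x)-4\hgt\theta(x)|\le C\rho$. Then (1) follows by Tate's limit argument.

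For (2), choose sections $\sigma_i:U_i\to G$ of $\pi$. The map
\[
(x,x')\mapsto\sigma_i(x)+\sigma_j(x')-\sigma_l(x+x')\in\VV
\]
is regular on the graph of the addition in $U_i\times U_j\times U_l$. By the ultrametric inequality, for a suitable $C$, the set
\[
G_v:=\bigcup_i\{\sigma_i(x)+z\mid x \text{ is centered in } U_i,\ z\in\VV(\Fb),\ \log\|z\|_v\le C\rho_v\}
\]
is closed under addition. It maps onto $A(\Fb)$, and $p\VV=0$. Hence $pG(\Fb)\subset G_v$.

The projective coordinates of $G$, divided by $\theta_i^a$, are regular on $\pi^{-1}U_i=U_i\times\VV$. So their logarithmic absolute values at a point of $G_v$ are at most $C\rho_v$. Summing over $v$ gives $\hgt(y)\le a\hgt\theta(\pi(y))+C\rho$, and we conclude by (1).

For (3), modular forms of a fixed weight embed the moduli space in a projective space. They pull back to regular sections of a power of the Hodge line bundle of a semistable model \cite[Ch.~V]{FC}. So the moduli point has height at most $Ch(A)$ in this embedding. On each of finitely many open sets, $(1:r_1:\dots:r_n)$ is given by homogeneous polynomials in these coordinates with constant coefficients. This gives (3).
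\end{proof}

\subsection{The subgroup of $p$-th multiples}

In the rest of this section, $A$ is a marked abelian variety over a field $F$ of characteristic $p>0$, and we work over $\Fb$. Let $\Fr:A\to A^{(p)}$ be the relative Frobenius, and let $\Ver:A^{(p)}\to A$ be the Verschiebung. The next lemma is standard.

\begin{Lemma}\label{lem:structure}
There is a closed immersion $\iota:A^{(p)}\to G$ of groups, defined over $F$, with $\iota\circ\Fr\circ\pi=[p]$ and $\pi\circ\iota=\Ver$. Its image is the kernel of a homomorphism $q:G\to\GG_a^g$. This homomorphism extends to a morphism $q:\Gb\to\PP^g$ that pulls back the hyperplane at infinity to $p\xi$.
\end{Lemma}

\begin{proof}
The map $[p]$ kills $\VV$ and has zero differential. So it factors as $\iota\circ\Fr\circ\pi$, and then $\pi\circ\iota=\Ver$.

The group $H=\ker\Ver$ is Cartier dual to the Frobenius kernel of the dual abelian variety. So $\Hom(H,\GG_a)$ has dimension $g$ and generates $\OO(H)$, and hence $H$ embeds in $\GG_a^g$. Pushing out $0\to H\to A^{(p)}\to A\to0$ gives a vector extension $G'$ that contains $A^{(p)}$. The composite $A^{(p)}\to G\to G'$ differs from the inclusion by a homomorphism $A^{(p)}\to\GG_a^g$, which must be zero. Thus $\iota$ is a closed immersion.

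If a linear form on $\VV$ vanishes on $\iota(H)$, then the push-out of $G$ along it splits, so the form is zero. Hence the coordinates $z_1,\dots,z_g$ of $\VV$ give a basis of $\Hom(H,\GG_a)$, and there are relations $z_i^p=\sum_jc_{ij}z_j$ on $H$. The map $q_0=(z_i^p-\sum_jc_{ij}z_j)_i$ on $\VV$ has a kernel of order $p^g$, which is therefore $\iota(H)$.

Since $G=(\VV\times A^{(p)})/H$, the map $q_0$ extends to a homomorphism $q$ with kernel $\iota(A^{(p)})$. For a local section $\sigma$ of $\pi$, we have $q(\sigma(x)+z)=q(\sigma(x))+q_0(z)$. The leading terms $z_i^p$ have no common zero at infinity, which proves the last assertion.
\end{proof}

We identify $A^{(p)}$ with its image in $G$, and consider the nef classes
\[
P:=p\xi,\qquad Q:=\tfrac1p\,\pi^*M
\]
on $\Gb$. On a fiber of $q$ in $G$, which is a torsor under $A^{(p)}$, the class $P$ is trivial. Since $\Ver^*M\equiv pM^{(p)}$, the class $Q$ restricts there to that of $M^{(p)}$.

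\begin{Lemma}\label{lem:period}
Let $U\subset\Gb$ be a subvariety that meets $G$ and is not invariant under any nonzero abelian subvariety of $A^{(p)}$. Put $i=\dim q(U)$ and $j=\dim U-i$, and assume that $i\ge1$. Then
\[
p\le C\,(P^i\cdot Q^j\cdot U)^g,
\]
where $C$ depends only on $g$.
\end{Lemma}

\begin{proof}
Put $T=q(U)$, and let $\Phi$ be the generic fiber of $U\to T$. It has dimension $j<g$. The projection formula gives $P^i\cdot Q^j\cdot U=\deg T\cdot\deg_Q\Phi$, and both factors are positive integers.

We claim that $\Phi$ has a closed point of degree at most $C(\deg_Q\Phi)^{j+1}$ over $\Fb(T)$. This is clear if $j=0$, so let $j\ge1$. A geometric component $\Phi_1$ of $\Phi$ has finite stabilizer. Otherwise it would be invariant under a nonzero abelian subvariety, which is defined over $\Fb$ by Chow's theorem and would preserve $U$.

As in \cite{Zh}, consider the difference map
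\[
\alpha:\Phi^{j+1}\to(A^{(p)})^j,\qquad(x_0,\dots,x_j)\mapsto(x_1-x_0,\dots,x_j-x_0).
\]
It is defined over $\Fb(T)$, and its fiber in $\Phi_1^{j+1}$ through $(x_0,\dots,x_j)$ is identified with $\bigcap_l(\Phi_1-x_l)$. No variety of positive dimension lies in $\Phi_1-x$ for all $x\in\Phi_1$. So this intersection is finite when the $x_l$ are general. Hence $\alpha$ is generically finite on some irreducible component $\Psi$ of $\Phi^{j+1}$.

Put $M'=M^{(p)}$. Intersect $\Psi$ with the pull-backs of $j(j+1)$ general members of $|M'^{\boxtimes j}|$. We obtain a nonempty finite scheme over $\Fb(T)$. By the parallelogram law, $2j\,M'^{\boxtimes(j+1)}-\alpha^*M'^{\boxtimes j}$ is nef. So this scheme has degree at most $C(\deg_Q\Phi)^{j+1}$, and the claim follows.

Let $T'\subset U$ be the closure of such a closed point. Then
\[
p^i\,(\xi^i\cdot T')=\deg(T'/T)\deg T .
\]
So the right-hand side is a positive multiple of $p$. It is at most $C(\deg T\cdot\deg_Q\Phi)^g$.
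\end{proof}

\subsection{Equations of low degree}

The following proposition is the heart of the paper.

\begin{Proposition}\label{prop:isolated}
There is an integer $C_1>a$, depending only on $g$, with the following property. Let $X_1\subset A$ be a subvariety with finite stabilizer, let $\Lambda\subset A(\Fb)$ be a finite subgroup, and put $X=X_1+\Lambda$. Assume that every irreducible component of $X$ is an irreducible component of an intersection of divisors that contain $X$ and are numerically equivalent to $\delta M$, where $\delta\ge1$. Let $\ell$ and $m$ be positive integers less than $p$, and put
\[
\eta=m/p,\qquad\tau=amp/\ell^2 .
\]
Suppose that
\[
\tau\ge C_1\eta^{-2g}\delta\qquad\text{and}\qquad p>C_1(\eta^{-g}\tau^g\deg_MX)^g .
\]
Then $Y:=([\ell]^{-1}X)^{(p)}\subset A^{(p)}\subset\PP^N$ is isolated in degree $C_1m$.
\end{Proposition}

\begin{proof}
Put $d=\dim X$ and $C_*=2^{4g}(2g)!$. The group $G/A^{(p)}$ has no $\ell$-torsion. So $Y$ is the preimage of $X^{(p)}$ under $[\ell]:\Gb\to\Gb$. The finite group $\Gamma=[\ell]^{-1}\Lambda^{(p)}$ permutes the components of $Y$ transitively.

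\emph{Step 1.} Let $W\subset\Gb$ be a subvariety of dimension $e>d$ that contains a component of $Y$, and put $U=W+\Gamma$. We show that, if $C_1$ is large enough,
\begin{equation}\label{eq:degU}
m^e\deg U>C_*\,m^d\deg Y .
\end{equation}
We have $U=[\ell]^{-1}U_0$, where $U_0=[\ell]U$ contains $X^{(p)}$ and is invariant under $\Lambda^{(p)}$. Since $\OO(m)|_{\Gb}\equiv[\ell]^*(\eta P+\tau Q)$, the failure of \eqref{eq:degU} means that
\begin{equation}\label{eq:fail}
(\eta P+\tau Q)^e\cdot U_0\le C_*\tau^d\deg_MX .
\end{equation}
We distinguish two cases.

Suppose first that $U_0\cap A^{(p)}$ has an irreducible component of dimension $d'>d$ that contains a component of $X^{(p)}$. Let $Z$ be the union of its translates by $\Lambda^{(p)}$, so that $Z\supset X^{(p)}$. B\'ezout's inequality, applied to $Z$ and the twists of the given divisors, yields
\[
\deg_MX\le\delta^{d'-d}\,(Q^{d'}\cdot Z).
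\]
Now intersect $U_0$ successively with the pull-backs by $q$ of $e-d'$ general hyperplanes through the origin. At each stage, keep only the components that contain a component of $Z$. A kept component of dimension greater than $d'$ does not lie in $A^{(p)}=q^{-1}(0)$, so each intersection is proper. The last cycle contains $Z$. Since $P$ and $Q$ are nef, we get $Q^{d'}\cdot Z\le P^{e-d'}\cdot Q^{d'}\cdot U_0$. Hence
\[
(\eta P+\tau Q)^e\cdot U_0\ge\eta^{2g}(\tau/\delta)^{d'-d}\tau^d\deg_MX\ge C_1\tau^d\deg_MX .
\]
This contradicts \eqref{eq:fail} if $C_1>C_*$.

Suppose next that there is no such component. Let $U_1$ be a component of $U_0$ that contains $X_1^{(p)}$. It meets $A^{(p)}$ and does not lie in it, so $i:=\dim q(U_1)\ge1$. Moreover, $U_1$ is not invariant under a nonzero abelian subvariety $A'\subset A^{(p)}$. Otherwise $U_0\cap A^{(p)}$ would contain $X_1^{(p)}+A'$, which has dimension greater than $d$ because $X_1$ has finite stabilizer. By \eqref{eq:fail},
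\[
P^i\cdot Q^{e-i}\cdot U_1\le C_*\eta^{-g}\tau^g\deg_MX .
\]
If $C_1$ is large enough, Lemma~\ref{lem:period} contradicts the assumption on $p$. This proves \eqref{eq:degU}.

\emph{Step 2.} Put $m_j=(2Nb)^jm$. Let $Z_j\subset\Gb$ be the intersection of all $\Gamma$-translates of all hypersurface sections of degree $m_j$ that contain $Y$. The sets $Z_j$ decrease, contain $Y$ and are invariant under $\Gamma$. By the choice of $b$, the set $Z_j$ is the zero set in $\PP^N$ of polynomials of degree $bm_j$.

Let $e_j$ be the largest dimension of a component of $Z_j$ that contains a component of $Y$. Suppose that $e_j=e_{j+1}=e>d$. Then some $W$ as in Step~1 is a component of both $Z_j$ and $Z_{j+1}$. The set $U=W+\Gamma$ is isolated in degree $bm_j$. Since $Y\subset U\subset Z_{j+1}$, we have $H_U(m_{j+1})=H_Y(m_{j+1})$. Lemma~\ref{lem:hilbert} gives
\[
\deg U\cdot\frac{(m_{j+1}/2)^e}{e!}\le\deg Y\cdot(2m_{j+1})^d .
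\]
As $m_{j+1}\ge m$, this contradicts \eqref{eq:degU}.

So the $e_j$ decrease strictly until they reach $d$, and $e_{2g}=d$. Thus $Y$ is isolated in degree $b(2Nb)^{2g}m$. It remains to take $C_1\ge b(2Nb)^{2g}$.
\end{proof}

\section{Application to the geometric Bogomolov problem}\label{sec:application}

We return to $K=k(B)$ with $k$ of characteristic zero.

\subsection{The key inequality}

\begin{Proposition}\label{prop:key}
There are $c_2>0$ and an integer $C_2\ge2$, depending only on $g$, with the following property. Let $A$ be a marked abelian variety over $\Kb$. Let $X_1\subsetneq A$ be a transverse subvariety with finite stabilizer, and put $X=X_1+\Lambda$ for a finite subgroup $\Lambda$. Let $\delta$ be a positive integer and let $\Sigma\subset X(\Kb)$. Assume that every irreducible component of $X$ is an irreducible component of $\hull{X}{\delta M}$, and that $X\subset\hull{\Sigma}{C_2\delta M}$. Then
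\[
\delta\,\sup_{\Sigma}\hh_M\ge c_2\,h(A).
\]
\end{Proposition}

\begin{proof}
Put
\[
\eta_0=(48gN^3C_1C_0^2)^{-1},\qquad\tau_0=C_1\eta_0^{-2g}\delta .
\]
Choose an integer $C_2>16N^3C_1^2\eta_0^{-2g}+1$, and put $\nu=C_2\delta$. Write $d=\dim X\ge1$, $h_0=h(A)$ and $\mu=\sup_\Sigma\hh_M$, and fix $\epsilon>0$.

\emph{Step 1: the data in characteristic zero.}
Replace $\Sigma$ by a finite subset such that every section of $M^{\otimes\nu}$ vanishing on it still vanishes on $X$. Choose finitely many divisors numerically equivalent to $\delta M$ whose intersection is $\hull{X}{\delta M}$.

A finite extension of $K$ rescales all heights by one factor. So we may assume that the marking, $X_1$, the divisors, and the points of $\Lambda$ and $\Sigma$ are defined over $K$. By semistable reduction \cite{KKMS}, we may also assume that $A$ is the generic fiber of a morphism $f:\mathcal{A}'\to B$, where $\mathcal{A}'$ is smooth and projective and the fibers are reduced with simple normal crossings.

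The Hodge bundle of $A$ is $\mathcal{W}=f_*\Omega^1_{\mathcal{A}'/B}(\log)$ (cf.\ \cite[Ch.~VI]{FC}). It has rank $g$ and degree $h_0$. It is nef: this is Fujita's theorem \cite{Fu} for jacobians, and $A$ is an isogeny factor of a jacobian. Let $\mathcal{W}_1$ be the first step of its Harder--Narasimhan filtration. It is semistable of slope at least $h_0/g$.

The sum map $X_1^g\to A$ is surjective, hence generically smooth. So no nonzero invariant $1$-form restricts to zero on $X_1$. Since the invariant forms generate $\Omega^1_{X_1}$, the wedge product
\begin{equation}\label{eq:wedge}
(\mathcal{W}_1\otimes\mathcal{W}^{\otimes(d-1)})_K\longrightarrow\Omega^d_{K(X_1)/K}
\end{equation}
is nonzero.

\emph{Step 2: reduction modulo $p$.}
Spread out these data over a finitely generated subring of $k$. For every large prime $p$, any nonzero localization of this ring at one element has a homomorphism to $\kappa=\overline{\mathbb{F}}_p$. We denote the reductions by the same letters and put $F=\kappa(B)$. After localizing, the following hold for every reduction.
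\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item The genus of $B$ is unchanged, and $\rho\le C_0h_0$.
\item The variety $X_1$ is geometrically integral with finite stabilizer. The scheme $X$ is geometrically reduced of the same degree as before, and its components are components of the intersection of the chosen divisors.
\item Every section of $M^{\otimes\nu}$ that vanishes on $\Sigma$ vanishes on $X$.
\item The model $\mathcal{A}'$ is as in Step~1, and the sections of $\mathcal{W}$ are relative logarithmic forms on it. The Harder--Narasimhan filtration of $\mathcal{W}$ is preserved, and \eqref{eq:wedge} is nonzero.
\item We have $\hh_M\le\mu+\epsilon$ on $\Sigma$.
\end{enumerate}
Indeed, Weil heights of finitely many points are preserved by a general specialization, so (a) follows from Lemma~\ref{lem:heights}~(3). Conditions (b)--(d) are constructible and hold at the generic point. For (e), choose $j$ with $2\cdot4^{-j}C_0^2h_0\le\epsilon$, and apply Lemma~\ref{lem:heights}~(1) to the points $2^jx$, $x\in\Sigma$, in both characteristics.

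From now on, $O(1)$ denotes a quantity that is bounded independently of $p$. Put
\[
m=\lceil\eta_0p\rceil,\qquad\ell=\bigl\lfloor p\sqrt{a\eta_0/\tau_0}\bigr\rfloor .
\]
For large $p$, these are positive and less than $p$. The numbers $\eta=m/p$ and $\tau=amp/\ell^2$ tend to $\eta_0$ and $\tau_0$ from above. So, for large $p$, Proposition~\ref{prop:isolated} shows that the geometrically reduced scheme $Y=([\ell]^{-1}X)^{(p)}\subset\PP^N_F$ is isolated in degree $C_1m$.

\emph{Step 3: $Y$ carries a form of weight $ph_0/g-O(1)$.}
Let $\Fr_B$ be the absolute Frobenius of $B$, and let $\gamma$ be the genus of $B$. If $\mathcal{E}$ is a semistable bundle of rank $r$, then the Harder--Narasimhan slopes of $\Fr_B^*\mathcal{E}$ differ from one another by at most $(r-1)\max\{2\gamma-2,0\}$ \cite{SB}. So all slopes of $\Fr_B^*\mathcal{W}_1$ are at least $ph_0/g-O(1)$, and all slopes of $\Fr_B^*\mathcal{W}$ are at least $-O(1)$.

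A bundle whose slopes are at least $2\gamma$ is globally generated. By \eqref{eq:wedge}, there are therefore line bundles $D_i$ and maps $\alpha_i:D_i\to\Fr_B^*\mathcal{W}$, for $1\le i\le d$, with two properties. First, $D=\bigotimes_iD_i$ has degree at least $ph_0/g-O(1)$. Second, the invariant form $\alpha=\alpha_1\wedge\dots\wedge\alpha_d$ on $A^{(p)}$ is nonzero on $X_1^{(p)}$. The \'etale map $[\ell]$ sends each geometric component of $Y$ onto a translate of $X_1^{(p)}$. So $\alpha$ is nonzero on each component of $Y$.

We check regularity at a prime divisor of the normalized closure $\mathcal{Y}'$ of $Y$, with local ring $\OO$. Let $t$ be a local parameter on $B$, chosen to vanish on the divisor if the divisor is vertical. By properness, $\Spec\OO$ maps to the model $\mathcal{A}'\times_{B,\Fr_B}B$ of $A^{(p)}$. Locally on this model, a section of $\Fr_B^*\mathcal{W}$ is a combination, with regular coefficients, of relative forms $du/u$ with $u$ invertible on the generic fiber. Hence, after trivializing $D$, the form $\alpha\wedge dt$ is an $\OO$-linear combination of forms
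\[
\frac{du_1}{u_1}\wedge\dots\wedge\frac{du_d}{u_d}\wedge dt .
\]
If the divisor is horizontal, the $u_i$ are units of $\OO$, and these forms are regular. If it is vertical, each of them is $t$ times a logarithmic form of top degree. The latter has at most a simple pole, so the product is again regular. This proves the assertion of Step~3.

\emph{Step 4: small points on $Y$.}
Put $S=\Fr([\ell]^{-1}\Sigma)\subset Y(\Fb)$. If $y=\Fr(x')$ with $\ell x'\in\Sigma$, then $y\in pG(\Fb)$ and $\pi(y)=px'$. By Lemma~\ref{lem:heights}~(2), (a) and (e),
\[
\hgt(y)\le\beta:=a(p/\ell)^2(\mu+\epsilon)+C_0^2h_0 .
\]

Every $M\otimes\mathcal{P}$ with $\mathcal{P}\in\Pic^0(A)$ is base-point free. So (c) implies that $X\subset\hull{\Sigma}{(\nu-1)M}$. Apply Lemma~\ref{lem:hull}~(2) to $[\ell]$, and twist by the Frobenius automorphism of $\Fb$. We get
\[
Y\subset\hull{S}{\ell^2(\nu-1)M^{(p)}} .
\]
The restriction of $\OO(8N^3C_1m)$ to $A^{(p)}$ has class $8N^3C_1\tau\ell^2M^{(p)}$. For large $p$, we have $8N^3C_1\tau\le16N^3C_1\tau_0<\nu-1$. By Lemma~\ref{lem:hull}~(1), every homogeneous polynomial of degree $8N^3C_1m$ that vanishes on $S$ therefore vanishes on $Y$.

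\emph{Step 5: conclusion.}
Proposition~\ref{prop:forms} now gives
\[
\frac{ph_0}{g}\le24N^3C_1m\beta+O(1)=24N^3C_1\,p\,\bigl(\tau(\mu+\epsilon)+\eta C_0^2h_0\bigr)+O(1).
\]
Divide by $p$, and let $p\to\infty$ and then $\epsilon\to0$. By the choice of $\eta_0$, we obtain
\[
\frac{h_0}{2g}\le24N^3C_1\tau_0\mu=24N^3C_1^2\eta_0^{-2g}\,\delta\mu .\qedhere
\]
\end{proof}

We adjust $c_2$ and $C_2$ so that they serve for all dimensions up to $g$. In the next proposition, $L$ is arbitrary and there is no assumption on the stabilizer.

\begin{Proposition}\label{prop:general}
Let $A$ be an abelian variety of dimension at most $g$ over $\Kb$, let $L$ be an ample $\QQ$-class, let $X\subsetneq A$ be transverse, and let $\Sigma\subset X(\Kb)$.
\begin{enumerate}
\item If $X$ is an irreducible component of $\hull{X}{L}$ and $X\subset\hull{\Sigma}{C_2L}$, then $\sup_\Sigma\hh_L\ge c_2h(A_X)$.
\item If $\hull{X}{L}\neq A$ and $X\subset\hull{\Sigma}{C_2^gL}$, then $\sup_\Sigma\hh_L\ge c_2C_2^{-g}h_{\min}(A)$.
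\end{enumerate}
\end{Proposition}

\begin{proof}
(1) Let $A_1$ be the identity component of $\Stab(X)$, and let $A_2$ be its orthogonal complement with respect to $L$. Let $\phi:A\to A/A_1$ be the quotient map, and let $L'$ be the $\QQ$-class on $A/A_1$ whose pull-back to $A_2$ is $L|_{A_2}$. The isogeny $A_1\times A_2\to A$ pulls $L$ back to $L|_{A_1}\boxtimes L|_{A_2}$. Hence $\hh_{L'}\circ\phi\le\hh_L$. Moreover, Lemma~\ref{lem:hull}~(2) and (3) give
\[
\hull{\phi^{-1}S}{tL}=\phi^{-1}\hull{S}{tL'}
\]
for all $S$ and $t$. So the hypotheses pass to $(A/A_1,L',\phi(X),\phi(\Sigma))$, and we may assume that $\Stab(X)$ is finite.

A multiple of $L$ is the pull-back of a principal polarization under an isogeny $A\to A'$. Choose a marking of $A'$. A sufficiently divisible multiple $\psi:A'\to A$ of the inverse quasi-isogeny satisfies $\psi^*L\equiv\delta M$ for a positive integer $\delta$. The set $\psi^{-1}X$ is the orbit under $\ker\psi$ of a transverse subvariety with finite stabilizer. By Lemma~\ref{lem:hull}~(2), Proposition~\ref{prop:key} applies to $\psi^{-1}X$ and $\psi^{-1}\Sigma$. Since $\hh_L\circ\psi=\delta\hh_M$ and $h(A')=h(A_X)$, we obtain (1).

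(2) Put $L_j=C_2^jL$. Choose irreducible components $V_j$ of $\hull{X}{L_j}$ with
\[
X\subset V_g\subset\dots\subset V_0\neq A .
\]
For some $j<g$, we have $V_j=V_{j+1}=:V$. This variety is transverse, and it is a component of $\hull{V}{L_j}=\hull{X}{L_j}$. Furthermore, $V\subset\hull{X}{L_{j+1}}=\hull{\Sigma}{C_2L_j}$. By (1), $\sup_\Sigma\hh_{L_j}\ge c_2h(A_V)$. Since $A_V$ is a nonzero quotient of $A$, we have $h(A_V)\ge h_{\min}(A)$.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $t$ be as in Lemma~\ref{lem:omega}, and let $\mu>\mu_L(X)$. The set $\Sigma$ of points of $X$ with $\hh_L\le\mu$ is dense in $X$. Proposition~\ref{prop:general}~(2), applied to $tL$, gives $t\mu\ge c_2C_2^{-g}h_{\min}(A)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:delta}]
If $X$ is a coset, then $A_X=0$ and there is nothing to prove. Otherwise, take $\mu$ and $\Sigma$ as in the previous proof, and pick $x_0\in\Sigma$. Let $A_0$ be the abelian subvariety generated by $X-X$, and choose a rational $t$ with $\delta<t\le2\delta$.

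The subvariety $X-x_0\subsetneq A_0$ is transverse. Restrict to $x_0+A_0$ those defining divisors that do not contain it. By Lemma~\ref{lem:hull}~(1), we see that $X-x_0$ is a component of its hull in $A_0$ with respect to $tL$. On $\Sigma-x_0$, we have $\hh_L\le4\mu$. So Proposition~\ref{prop:general}~(1) gives $8\delta\mu\ge c_2h(A_X)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Take $c(g)$ with $4c(g)<c_2C_2^{-g}$. Let $\Sigma$ be the set in the theorem, and put $\delta'=C_2^g\delta$. Let $V\subset A$ be a subvariety that meets $\Sigma$, and let $T$ be the smallest coset containing $V$. We claim that one of the following holds.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item The coset $T$ is contained in the closure $\overline{\Sigma}$.
\item The set $\Sigma\cap V$ lies in an effective Cartier divisor on $V$ whose class is $\delta L|_V$ or $\delta'L|_V$.
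\end{enumerate}
Pick $x_0\in\Sigma\cap V$. If $V\not\subset Z$, then an equation of $Z$ gives (ii). If $T\subset Z$, then $\Sigma$ contains the translates of $x_0$ by all torsion points of $T-x_0$, and (i) holds. In the remaining case, $V-x_0$ is transverse in $T-x_0$, and its hull with respect to $\delta L$ is a proper subset. On $(\Sigma\cap V)-x_0$, we have
\[
\hh_{\delta L}\le4c(g)h_{\min}(A)<c_2C_2^{-g}h_{\min}(T-x_0).
\]
By Proposition~\ref{prop:general}~(2), the hull of this set with respect to $\delta'L$ does not contain $V-x_0$. This gives (ii) and proves the claim.

If $V$ is a component of $\overline{\Sigma}$, then (ii) is impossible. So $V=T$ is a coset.

Now start with the collection $\{A\}$. Discard the members that do not meet $\Sigma$, and replace each member $V\not\subset\overline{\Sigma}$ by the components of the divisor in (ii). The collection always covers $\Sigma$, and the sum of $\delta'^{\dim V}\deg_LV$ over its members does not increase. Repeating this, we reach a collection whose members all lie in $\overline{\Sigma}$. It contains every component $T_i$ of $\overline{\Sigma}$. Hence $\sum_i\delta'^{\dim T_i}\deg_LT_i\le\delta'^g\deg_LA$.
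\end{proof}

\begin{Remark}\label{rem:GBC}
The proofs above do not use the geometric Bogomolov conjecture, and they imply it in characteristic zero. Suppose that $\mu_L(X)=0$, and let $A_0$ be generated by $X-X$. The image of $X$ in $A/A_0$ is a point of height zero. So we may assume that $X\subset A_0$, after translating by a special point. By Theorem~\ref{thm:delta}, $h(A_X)=0$, so $A_X$ is constant. The image of $X$ in $A_X$ has dense small points, so it is constant by \cite[Proposition~3.2]{Ya}. Its preimage $X$ is therefore special.
\end{Remark}

\subsection{Sharpness}

\begin{Remark}\label{rem:sharp}
Let $A$ be marked and let $1\le d<g$. Let $X$ be the intersection of $\theta(A)$ with $g-d$ general hyperplanes defined over $k$. The points cut out on $X$ by $d$ further general hyperplanes over $k$ are dense. Their Weil heights are bounded by the height of the Chow form of $\theta(A)$, which is at most $C(g)\rho$. So $\mu_M(X)\le C(g)h(A)$ by Lemma~\ref{lem:heights}.

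For each $n$, the set $X_n=[n]^{-1}X$ is a smooth complete intersection of ample divisors. Hence it is irreducible and transverse, and it has finite stabilizer. It is cut out in degree $n^2$, and
\[
\omega_M(X_n)\le n^2,\qquad\frac{\deg_MX_n}{\deg_MA}=n^{2(g-d)},\qquad\mu_M(X_n)\le\frac{C(g)h(A)}{n^2}.
\]
Thus Theorem~\ref{thm:delta} is sharp up to the constant, for every value of $h(A)$ and in every dimension. The same is true of Theorem~\ref{thm:main} when $A$ is simple or a power of a simple abelian variety. Finally, $Z=A[n]$ is defined in degree $O(n^2)$ and consists of $n^{2g}$ points of height zero. So the exponent $g$ in Theorem~\ref{thm:count} cannot be lowered.
\end{Remark}

\begin{Proposition}\label{prop:charp}
Let $K$ have characteristic $p>0$, and let $A$ be an ordinary abelian variety of dimension at least $2$ over $\Kb$. Then there are transverse subvarieties $X_n\subsetneq A$ such that $\omega_L(X_n)\to\infty$ and $\mu_L(X_n)\,\omega_L(X_n)^2$ is constant. In particular, Problem~\ref{prob} has a negative answer for the square of a non-constant elliptic curve.
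\end{Proposition}

\begin{proof}
Let $X_0$ be a smooth ample divisor, and put $X_n=([p^n]^{-1}X_0)_{\mathrm{red}}$. Since $\Kb$ is perfect, $[p^n]$ is the composite of the \'etale Verschiebung $A\to A^{(p^{-n})}$ and the Frobenius $A^{(p^{-n})}\to A$. The latter pulls $X_0$ back to $p^nX_0^{(p^{-n})}$. So $X_n$ is smooth and $X_n\equiv p^nX_0$.

Being smooth and ample, $X_n$ is irreducible and transverse. It is a divisor, so $\omega_L(X_n)=p^n\omega_L(X_0)$. On the other hand, $\mu_L(X_n)=p^{-2n}\mu_L(X_0)$.
\end{proof}

\appendix
\section{Hilbert functions}

We record the estimates used above. Part (1) is due to Chardin \cite{Ch}, and part (2) to Chardin and Philippon \cite{CP}. We include a proof of (2) because we apply it to a non-reduced scheme.

\begin{Lemma}\label{lem:hilbert}
Let $Y\subset\PP^N$ be a closed subscheme of pure dimension $d$ over an infinite field $F$.
\begin{enumerate}
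\item If $Y$ is geometrically reduced, then $H_Y(n)\le\deg Y\binom{n+d}{d}$ for all $n\ge0$.
\item If $Y$ is isolated in degree $m$, then $H_Y(n)\ge\deg Y\binom{n-Nm+d}{d}$ for all $n\ge Nm$.
\end{enumerate}
\end{Lemma}

\begin{proof}[Proof of (2)]
Choose coordinates such that $x_0,\dots,x_d$ have no common zero on $Y$. Put $c=N-d$ and $F'=F(x_1/x_0,\dots,x_d/x_0)$. The generic fiber $Y_0$ of $Y\to\PP^d$ is a subscheme of length $\deg Y$ in $\Spec F'[z_1,\dots,z_c]$.

Taking general linear combinations of the equations, we find $g_1,\dots,g_c$ of degree at most $m$ in the ideal of $Y_0$ such that the points of $Y_0$ are isolated common zeros. Let $O$ be the product of the local rings of $F'[z]/(g_1,\dots,g_c)$ at these points. Write
\[
g_i(z)-g_i(z')=\sum_jg_{ij}(z,z')(z_j-z_j'),\qquad\deg g_{ij}<m .
\]
By the duality of Scheja and Storch for complete intersections \cite{SS}, the tensor $\det(g_{ij})\in O\otimes_{F'}O$ is nondegenerate. Hence $O$, and so also its quotient $\OO(Y_0)$, is spanned by monomials of degree at most $c(m-1)$.

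After homogenizing, we obtain $\deg Y$ monomials of degree $Nm$ that are linearly independent over $F[x_0,\dots,x_d]$ in the homogeneous coordinate ring of $Y$. This gives the bound.
\end{proof}

\end{document}
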